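\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, amsfonts}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\KS}{KS}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def \F {{\mathbb F}}
\def \P {{\mathbb P}}
\def \A {{\mathbb A}}
\def \Z {{\mathbb Z}}
\def \Q {{\mathbb Q}}
\def \cO {{\mathcal O}}
\def \cK {{\mathcal K}}
\def \cM {{\mathcal M}}
\def \cN {{\mathcal N}}
\def \cC {{\mathcal C}}

\title[Random curves over function fields]
{The rational points of a random curve over a function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\baselineskip 14pt

\section{Introduction}

This note is about the rational points of a curve of genus at least $2$ over a global function field, drawn at random from a family. The field and the genus are fixed, and the height of the coefficients grows. We prove that, when the constant field is large, $100\%$ of the curves have no points other than those of the generic member of the family. For plane curves and hyperelliptic curves this is the function field form of conjectures of Poonen and Voloch \cite{pv} and of Poonen and Stoll \cite{ps}. The proof rests on a rigidity statement: a point of moderate height which survives almost all deformations of the coefficients must come from the generic curve.

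Let $K$ be a global function field of characteristic $p$ and genus $\gamma$, with constant field $\F_q$, and let $y=(y_1,\dots,y_N)$ be indeterminates. A \emph{family} is a smooth, projective, geometrically connected curve $C\subset\P^n_{K(y)}$ of genus $g\geq 2$. It has \emph{complexity at most $D$} if $n,N\leq D$ and $C$ is cut out, as a scheme, by forms of degree $D$ whose coefficients are polynomials in $K[y]$ of degree at most $D$. It \emph{varies separably} if the Kodaira--Spencer class $\KS(\partial/\partial y_i)\in H^1(C,T_C)$ is nonzero for some $i$. In that case its moduli depend on $y$, and $C(\overline K(y))$ is finite by Samuel's theorem \cite{sa}.

Substituting $y=b$ in the equations gives a scheme $C_b$. Fix a dense open set $U\subset\A^N_K$ over which the $C_b$ are smooth, geometrically connected curves of genus $g$, and over which the elements $\sigma$ of $C(\overline K(y))$ specialize to distinct points $\sigma(b)$. A point of $C_b(K)$ is \emph{new} if it is not $\sigma(b)$ for any $\sigma\in C(K(y))$. For a divisor $E$ of $K$, let $L(E)$ be its Riemann--Roch space. If $K=\F_q(t)$ and $E=B\cdot\infty$, this is the set of polynomials of degree at most $B$.

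\begin{theorem}\label{thm1}
For every $D$ there are $q_0$ and $\delta>0$ with the following property. Suppose that $q\geq q_0$, and let $C$ be a family over $K$ of complexity at most $D$ which varies separably. Let $E_1,\dots,E_N$ be effective divisors with $B\leq\deg E_i\leq DB$, and put $L=L(E_1)\times\dots\times L(E_N)$. Then
\[
\frac{\#\{b\in L;\ b\notin U \text{ or } C_b(K)\text{ contains a new point}\}}{\#L}=O\left(q^{-\delta B}\right),
\]
where the implied constant depends only on $D$, $K$, $C$ and $U$.
\end{theorem}

To see why one expects this, consider plane curves of degree $d\geq4$ over $\F_q(t)$ with coefficients of degree at most $B$. A point whose coordinates are coprime polynomials of degree $h$ imposes $dh+B+1$ linear conditions on the curve, and there are about $q^{3h}$ such points. If the conditions were always independent, the expected number of rational points would be at most about
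\[
\sum_{h\geq0}q^{3h}q^{-dh-B}=O\left(q^{-B}\right).
\]
They are independent for $h\leq B$. But once $h$ is a large multiple of $B$ there are more conditions than coefficients, and in a general family the conditions are not even linear. We show instead that for most $b$ every point has height $O(B)$, and that acquiring a new point of such height costs a number of conditions at least proportional to $B$.

\begin{remark}
The constant $q_0$ does not depend on $p$ or $\gamma$, so all large prime fields are allowed as constant fields. We have not computed it. The size of $q$ is used only at the end of Section \ref{count}, to absorb an exponential loss in B\'ezout's theorem. We prove nothing for small $q$, or over number fields.
\end{remark}

The universal families of plane curves and of hyperelliptic curves satisfy the hypotheses, and their generic members have only the obvious points. This gives the next two results, in which $E$ is an effective divisor of degree $B$.

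\begin{corollary}\label{plane}
For every $d\geq4$ there are $q_0$ and $\delta>0$ such that, if $q\geq q_0$, the proportion of ternary forms of degree $d$ with coefficients in $L(E)$ that have a zero in $\P^2(K)$ is $O(q^{-\delta B})$.
\end{corollary}

\begin{corollary}\label{hyper}
For every $g\geq2$ there are $q_0$ and $\delta>0$ such that, if $q\geq q_0$ is odd, the following statements hold outside a proportion $O(q^{-\delta B})$ of the coefficients.
\begin{enumerate}
\item The smooth projective model of $w^2=a_0x^{2g+2}+\dots+a_{2g+2}$, with $a_i\in L(E)$, has no $K$-point.
\item The smooth projective model of $w^2=x^{2g+1}+a_1x^{2g}+\dots+a_{2g+1}$, with $a_i\in L(iE)$, has no $K$-point except the point at infinity.
\end{enumerate}
\end{corollary}

Finally, we note that local obstructions account for very little of Corollary \ref{plane}. Combined with the following standard estimate, it shows that for large $q$ most plane curves of degree $d$ over $\F_q(t)$ violate the Hasse principle.

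\begin{proposition}\label{local}
Let $d\geq4$ and $B\geq1$. Among the ternary forms of degree $d$ whose coefficients are polynomials in $\F_q[t]$ of degree at most $B$, a proportion $1-O_d(1/q)$ have a nontrivial zero over every completion of $\F_q(t)$.
\end{proposition}

\subsection*{Some related work}
Poonen and Voloch \cite{pv} conjectured that the hypersurfaces of degree $d>n+1$ in $\P^n_\Q$ with a rational point have density zero. Their companion conjecture for $d\leq n$ was proved, except for cubic surfaces, by Browning, Le Boudec and Sawin \cite{bls}. For curves of genus at least $2$, the main results on the full families come from averages of Selmer groups and Selmer sets. Bhargava \cite{bh} showed that the proportion of hyperelliptic curves over $\Q$ with no rational point tends to $1$ as $g\to\infty$. Poonen and Stoll \cite{ps} proved that the proportion of odd degree curves with exactly one rational point is positive for $g\geq3$ and tends to $1$ with $g$, and they conjectured that it equals $1$ for every $g\geq2$. Shankar and Wang \cite{sw} treated monic curves of even degree. Over function fields, Selmer averages were studied by Dao \cite{dao}, and Bhargava, Shankar and Wang \cite{bsw} recently extended the theorem of \cite{bh} to all global fields of characteristic different from $2$.

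In these works the proportion approaches $1$ only as the genus grows. Here it equals $1$ in each fixed genus, including genus $2$ and plane quartics, and no parametrization of Selmer elements is needed. We have not found such a result for either family in the published literature.

On the geometric side, Graber, Harris, Mazur and Starr \cite{ghms}, Graber and Starr \cite{gs} and Qu \cite{qu} show in various settings that sections over a very general curve in the base of a family come from the whole base. Such statements exclude countably many subvarieties, so they do not control curves defined over a finite field. Proposition \ref{codim} below bounds the codimension of these subvarieties for sections of bounded height. As in Green's proof of the explicit Noether--Lefschetz theorem \cite{gr}, we exploit a tangent space of small codimension. We conclude with a truncated form of the Borel--Dwork rationality criterion \cite{dw}, proved by a determinant estimate of the kind used by Bost \cite{bo}.

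\section{Heights}\label{heights}

Let $k=\overline{\F}_q$, let $F=kK$, and let $X$ be the smooth projective curve over $k$ with function field $F$. The letter $v$ denotes a closed point of $X$, with completed local ring $\cO_v$ and fraction field $F_v$. The height of $P=(x_0:\dots:x_n)\in\P^n(F)$ is $h(P)=-\sum_v\min_i\ord_v x_i$, and $h(f)=h(1:f)$ for $f\in F$. Fix a separating element $t\in K$ and put $\partial=d/dt$, so that the kernel of $\partial$ on $F$ is $F^p$. We regard
\[
V=L\otimes k=H^0(X,\cM),\qquad \cM=\cO_X(E_1)\oplus\dots\oplus\cO_X(E_N),
\]
as an affine space over $k$, whose points are elements of $F^N$.

The constants $c_1,c_2,\dots\geq1$ depend only on $D$. We assume throughout that $B$ is large in terms of $D$, $K$ and $C$. A nonzero polynomial vanishes on a proportion $O(q^{-B})$ of $L$, so we are free to shrink $U$ in any way that does not depend on the $E_i$.

\subsection{Subvarieties of small codimension}
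Part (1) of the next lemma is a geometric form of the principle behind Poonen's sieve \cite{po}, that a random function and its derivative behave independently.

\begin{lemma}\label{large}
Suppose that $B>12\gamma+4$, and let $Z\subset V$ be an irreducible subvariety of codimension at most $B/4$.
\begin{enumerate}
\item If $\Theta\in F[y,y']$ is a nonzero polynomial in $2N$ variables, then $\Theta(b,\partial b)\neq0$ on a dense open subset of $Z$.
\item If $j\in F(y)\setminus F$, then $h(j(b))>B/4$ on a dense open subset of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $Z$ have arbitrary codimension $c$, and let $V_0$ be its tangent space at a smooth point. The intersection $V_i$ of $V_0$ with the $i$th factor of $V$ has dimension at least $\deg E_i+1-\gamma-c$. The $k$-linear maps $b\mapsto b$ and $b\mapsto(b,\partial b)$ induce morphisms $Z_F\to\A^N_F$ and $Z_F\to\A^{2N}_F$. Since $Z(k)$ is dense in $Z_F$, the image of $Z(k)$ under either map is Zariski dense as soon as the differential is surjective.

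For the first map this holds when every $V_i$ is nonzero. Thus the zero set in $V$ of a nonzero element of $F[y]$ has codimension at least $B+1-\gamma$.

If the differential of the second map is not surjective, then for some $i$ all $u\in V_i$ satisfy a nontrivial equation $\alpha u+\alpha'\partial u=0$ over $F$. The ratio of two nonzero solutions lies in $F^p$. So if $u_0\in V_i$ is nonzero, every element of $V_i$ is $u_0f^p$ with $f$ a section of $\lfloor (E_i+\operatorname{div}u_0)/p\rfloor$. Hence $\dim V_i\leq\frac12\deg E_i+1$, and $c\geq B/2-\gamma>B/4$. This proves (1).

For (2), write $j=j_1/j_0$ with $j_0,j_1\in F[y]$, and fix a divisor $A$ of degree $\lfloor B/4\rfloor+\gamma$ on $X$. By Riemann--Roch, every element of $F$ of height at most $B/4$ is a ratio $f_1/f_0$ of sections of $\cO_X(A)$. The nonzero pairs $(f_0,f_1)$ form a variety of dimension at most $B/2+2\gamma+2$, and for each of them $f_0j_1-f_1j_0$ is a nonzero polynomial. So the $b$ with $h(j(b))\leq B/4$ lie in a closed set of codimension at least $B/2-3\gamma-1>B/4$.
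\end{proof}

\subsection{Points of large height}
We need a version of the effective Mordell theorem which is uniform in the family. The method is Grauert's \cite{gra}. The following lemma is known (see \cite{sz,bv}), and we recall its proof.

\begin{lemma}\label{ample}
Let $Y$ be a smooth projective curve of genus at least $2$ over an algebraically closed field, and let $\mathcal J\to Y$ be a nontrivial torsor under $T_Y$. In the natural $\P^1$-bundle compactifying $\mathcal J$, the section at infinity is ample.
\end{lemma}

\begin{proof}
This section has self-intersection $\deg\omega_Y>0$. By the Nakai--Moishezon criterion it suffices to show that $\mathcal J$ contains no complete curve. If it does, the torsor becomes trivial on a finite cover $Y_1\to Y$, and we may take the extension of function fields to be normal. The trivialization is unique because the pullback of $T_Y$ has negative degree. It therefore descends to $Y_1/\operatorname{Aut}(Y_1/Y)$, which is purely inseparable over $Y$. In characteristic $0$ this is a contradiction. In characteristic $p$ it shows that the class of $\mathcal J$ is killed by a power of the Frobenius map $\mathrm{Fr}$. But for $m\geq1$ the kernel of $H^1(\omega_Y^{-m})\to H^1(\omega_Y^{-pm})$ is a quotient of
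\[
H^0\left(\omega_Y^{-m}\otimes \mathrm{Fr}_*\cO_Y/\cO_Y\right)\subset H^0\left(\omega_Y^{-m}\otimes\mathrm{Fr}_*\omega_Y\right)=H^0\left(\omega_Y^{1-pm}\right)=0. \qedhere
\]
\end{proof}

\begin{proposition}\label{upper}
There are a constant $c_1$ and a nonzero polynomial $\Theta\in K[y,y']$ of degree at most $c_1$ such that, if $b\in V\cap U(F)$ and $\Theta(b,\partial b)\neq0$, then $h(P)\leq c_1B$ for all $P\in C_b(F)$.
\end{proposition}

\begin{proof}
After discarding dependent equations and shrinking $U$, we may assume that $C$ is defined by $\binom{n+D}{n}$ forms. Consider the affine space over $\Z$ of all such tuples of forms. The tuples that define smooth, geometrically connected curves of genus at least $2$ form a constructible set. By generic flatness, it is a finite union of integral locally closed subschemes $T$, each a principal open subset of its closure, over which the universal scheme $\cC\to T$ is smooth. In particular $g$ is bounded in terms of $D$.

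For a scheme $Y$ let $Y'$ be its tangent scheme over $\Z$, so that $Y'(R)=Y(R[\epsilon])$ with $\epsilon^2=0$. Then $\cC'\to\cC\times_TT'$ is a torsor under the relative tangent bundle. Its class is a section of a vector bundle on $T'$, whose value at a point is the Kodaira--Spencer class of the corresponding first order deformation. Cover the locus where this section is nonzero by finitely many principal open sets $T'_\psi$, and let $\mathcal J$ be the part of $\cC'$ over one of them. Ampleness can be checked on fibres, so Lemma \ref{ample} shows that $\mathcal J$ is affine. Hence there are $x_0^*,\dots,x_n^*\in H^0(\mathcal J,\cO(-1))$ with $\sum x_ix_i^*=1$.

Fix generators $\varphi_1,\dots,\varphi_s$ of the coordinate ring of $T'_\psi$. On the chart $x_a\neq0$, the function $x_ax_i^*$ is a polynomial with integer coefficients in the $\varphi_l$, the $x_l/x_a$ and the differentials $d(x_l/x_a)$. These choices are finite in number and depend only on $D$. Let $c_0$ bound the degrees of the polynomials.

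The family $C$ is a $K(y)$-point of one of the schemes $T$. The derivation $\partial+\sum y_i'\,\partial/\partial y_i$ lifts it to a $K(y,y')$-point of $T'$, with class
\[
\KS(\partial)+\sum_i y_i'\,\KS(\partial/\partial y_i)\neq0.
\]
So this point lies in some $T'_\psi$. Its coordinates $\varphi_l(y,y')$ are rational functions of degree bounded in terms of $D$, and we let $\Theta$ be a common denominator of bounded degree.

Suppose that $\Theta(b,\partial b)\neq0$, and let $P=(x_0:\dots:x_n)\in C_b(F)$. The homomorphism $f\mapsto f+\epsilon\,\partial f$ lifts $P$ to an $F$-point of $\mathcal J$. Choose $i$ so that $x_i^*$ is nonzero there. Using the coordinates $x_l$, we view its value as an element of $F^\times$. Let $e_v\geq0$ be the largest of $\ord_v(dt)$ and the pole orders of the $\varphi_l(b,\partial b)$ at $v$. If $f$ is regular at $v$, then $\partial f$ has a pole of order at most $e_v$. Working in a chart where all $x_l/x_a$ are regular at $v$, we get
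\[
\ord_vx_i^*+\min_l\ord_vx_l\geq-c_0e_v.
\]
Summing over $v$ gives $h(P)\leq c_0\sum e_v$. Since $h(b_i)\leq DB$ and $h(\partial b_i)\leq2DB+O(1)$, the right side is at most $c_1B$ for large $B$.
\end{proof}

\subsection{The normal bundle of a point}
Let $Y$ be a smooth, projective, geometrically connected curve of positive genus over $F$, and let $\cN$ be the smooth locus of its minimal regular model over $X$. Liu and Tong \cite[Theorem 1.1]{lt} proved that $\cN$ is the N\'eron model of $Y$: for every smooth $X$-scheme $S$, each morphism $S_F\to Y$ extends to $S\to\cN$. A point $P\in Y(F)$ extends to a section of $\cN$, and we write $-\nu(P)$ for the degree of its normal bundle.

For a power $Q$ of $p$, let $C^{(Q)}$ be the family obtained by raising all the coefficients in $K[y]$ of the equations of $C$ to the power $Q$.

\begin{proposition}\label{lower}
There are a constant $c_2$ and a function $j\in K(y)\setminus K$ such that, after shrinking $U$,
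\[
\nu(P)\geq Q\,h(j(b))/c_2
\]
for all $b\in U(F)$, all powers $Q$ of $p$ and all $P\in C^{(Q)}_b(F)$.
\end{proposition}

\begin{proof}
For a suitable $m\geq2$, a power of the line bundle $\lambda_m=\det\pi_*\omega^{m}$ descends to a very ample line bundle on the coarse moduli space $\overline M_g$ over $\Z$ \cite{ko} (see also \cite{clm}). Fix the resulting projective embedding, and let $j$ be a nonconstant ratio of two coordinates of the moduli point of $C$. Such a ratio exists. Otherwise, since the scheme of isomorphisms between two curves of genus $g$ is unramified, $C$ would become constant over a separable extension of $\overline K(y)$, and all the $\KS(\partial/\partial y_i)$ would vanish. The moduli point of $C_b^{(Q)}$ is obtained from that of $C_b$ by raising the coordinates to the power $Q$. So it suffices to show that the moduli point of any curve $Y/F$ of genus $g$ has height at most $c_2\nu(P)$, for every $P\in Y(F)$.

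Take a cover $X_1\to X$, of degree $d$, over which $Y$ has semistable reduction. Let $\pi:\mathcal Y\to X_1$ be the minimal regular model and $P_1$ the section given by $P$. The N\'eron property gives a morphism $\cN\times_XX_1\to\mathcal Y$ which is the identity on generic fibres. Comparing normal bundles, we find that $\nu(P_1)\leq d\,\nu(P)$.

Following Arakelov \cite{ar}, filter $\pi_*\omega^m$ by the order of vanishing along $P_1$. The $i$th graded piece injects into the restriction of $\omega^m(-iP_1)$ to $P_1$, which has degree $(m+i)\nu(P_1)$, and it is zero for $i>m(2g-2)$. Since $\deg\lambda_m\geq0$, we get $\nu(P_1)\geq0$ and $\deg\lambda_m\leq c\,\nu(P_1)$ with $c$ depending only on $g$. The height of the moduli point is a fixed multiple of $d^{-1}\deg\lambda_m$, and the result follows.
\end{proof}

\section{Rigidity}\label{rigidity}

We will apply the result of this section to $C^{(Q)}$, so we allow a little more generality. Let $C\subset\P^n_{F(y)}$ be a smooth, geometrically connected curve of positive genus, cut out by forms $G(y;x)$ of degree $D$ in $x$ and of degree at most $D'$ in $y$. As before, $U$ is an open set over which the fibres are such curves.

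\begin{proposition}\label{rigid}
Let $A$ be a divisor of degree $H\geq0$ on $X$, let $S$ be a smooth irreducible variety over $k$, and let
\[
\beta:S\to V,\qquad x:S\to H^0(X,\cO_X(A))^{n+1}
\]
be morphisms. Suppose that $\beta$ has injective differential everywhere and that $c=\dim V-\dim S\leq B/4$. Put
\[
e=c+(N+2)\gamma+1,\qquad m=\lfloor4(N+1)H/B\rfloor+1,\qquad J=D'+nDm+1.
\]
Suppose that for every $z\in S(k)$ we have $\beta(z)\in U(F)$, the sections $x_i(z)$ have no common zero, and they define a point $P_z\in C_{\beta(z)}(F)$ with
\begin{equation}\label{hyp}
\nu(P_z)>J(c+e).
\end{equation}
Then for every $z\in S(k)$ there is a point $\sigma\in C(F(y))$ which, if it is defined at $\beta(z)$, takes the value $P_z$ there.
\end{proposition}

Here $B$ only needs to be large in terms of $\gamma$. The strategy is to view $\beta$ as a morphism $\phi:S_F\to\A^N_F$, and to show that $P_z$ is constant to order $J$ along the fibres of $\phi$. It then defines a truncated power series in $y$. This series satisfies good estimates at every $v$, and the product formula forces it to agree with a rational function of small degree.

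\subsection{Lifting discs}
Fix $z\in S(k)$, put $b=\beta(z)$, and choose formal coordinates $s=(s_1,\dots,s_r)$ on $S$ at $z$. Then $\beta(s)$ and $x(s)$ are power series with coefficients in $V$ and in $H^0(X,\cO_X(A))^{n+1}$, and $G(\beta(s);x(s))=0$. The linear part of $\beta(s)$ is a map of vector bundles $M:\cO_X^r\to\cM$. It is injective on global sections, and the image $V_0$ of $k^r$ has codimension $c$ in $V$. Let $\cK$ be the kernel of $M$, and let $\mu_v$ be the length of its cokernel at $v$.

\begin{lemma}\label{bundle}
The map $M$ is generically surjective and $\sum_v\mu_v\leq c$. If $E_0$ is an effective divisor of degree $e$, then $\cK(E_0)$ is generated by its global sections.
\end{lemma}

\begin{proof}
If the first assertion fails, the cokernel of $M$ has a quotient $\mathcal R$ of length $c+1$. It is killed by an effective divisor of degree $c+1$, and $B-c-1\geq2\gamma-1$, so $V\to H^0(\mathcal R)$ is surjective. This map kills $V_0$, a contradiction.

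For the second assertion it suffices to show that $H^1(\cK(E_0-v))=0$ for all $v$. If not, Serre duality gives a nonzero map $\cK\to\omega_X(v-E_0)$. Let $\cK_1$ be its kernel. As $\deg\cK\geq-\deg\cM$, the vector bundle $\mathcal G=\cO_X^r/\cK_1$ has rank $N+1$ and degree at most $\deg\cM+2\gamma-1-e$. It is globally generated, so it contains $\cO_X^{N+1}$ with a quotient of length $\deg\mathcal G$, and $h^0(\mathcal G)\leq\deg\mathcal G+N+1$. Since $M$ factors through $\mathcal G$, the space $k^r$ injects into $H^0(\mathcal G)$. Hence
\[
\deg\cM+N(1-\gamma)-c=r\leq\deg\cM+2\gamma-e+N.
\]
This says that $e\leq c+(N+2)\gamma$, which is false.
\end{proof}

In particular $\phi$ is smooth at $z$, and the tangent space of its fibre is the generic stalk $\cK_F\subset F^r$.

\begin{lemma}\label{lift}
Let $\tau$ be a uniformizer at $v$.
\begin{enumerate}
\item For every $\xi\in\cK_F\cap\cO_v^r$ there is $s(u)\in(u\,\cO_v[[u]])^r$ with $\beta(s(u))=b$ and $s'(0)=\tau^{\mu_v}\xi$.
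\item There is $s_v(y)\in F_v[[y]]^r$, without constant term, such that $\beta(s_v(y))=b+y$, and such that the coefficients of $s_v$ lie in $\cO_v$ after each $y_i$ is replaced by $\tau^{2\mu_v-\ord_vE_i}y_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiply the $i$th coordinate of $\beta$ by $\tau^{\ord_vE_i}$, so that $\beta(s)$ and $M$ have coefficients in $\cO_v$. Put $\varpi=\tau^{\mu_v}$. There is a matrix $M'$ over $\cO_v$ with $MM'=\varpi I$. Substituting $s=\varpi(u\xi+M'w)$, where $w=(w_1,\dots,w_N)$, gives
\[
\beta(s)-b=\varpi^2\left(w+\Psi(u,w)\right),
\]
where $\Psi$ has coefficients in $\cO_v$ and only terms of degree at least $2$. By successive approximation, the equation $w+\Psi(u,w)=\eta$ has a solution $w\in\cO_v[[u,\eta]]^N$ which equals $\eta$ up to terms of degree at least $2$. Setting $\eta=0$ gives (1), and setting $u=0$ gives (2).
\end{proof}

\subsection{The point along a fibre}
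The formal fibre of $\phi$ at $z$ has coordinate ring $F[[s]]/(\beta(s)-b)$, and $x(s)$ maps it to the fixed curve $C_b$.

\begin{lemma}\label{schwarz}
This map is constant modulo the $J$th power of the maximal ideal.
\end{lemma}

\begin{proof}
Let $\zeta$ be a local parameter on $C_b$ at $P_z$. Suppose that its pullback to the formal fibre is nonzero, of order $\kappa$. The initial term is a nonzero form $\Phi$ of degree $\kappa$ on $\cK_F$. By Lemma \ref{bundle}, the $k$-space $H^0(\cK(E_0))$ spans $\cK_F$ over $F$. As $k$ is infinite, it contains a vector $\xi$ with $\Phi(\xi)\neq0$. Let $\theta$ be the tangent vector to $C_b$ at $P_z$ with $d\zeta(\theta)=\Phi(\xi)$. It is a nonzero rational section of the normal bundle of $P_z$ in the N\'eron model $\cN$ of $C_b$. We bound its poles.

Fix $v$ and put $a_v=\mu_v+\ord_vE_0$. Lemma \ref{lift}(1) gives an arc $s(u)$ in the fibre, with coefficients in $\cO_v$ and with $s'(0)=\tau^{a_v}\xi$. After trivializing $\cO_X(A)$ at $v$, the series $x_i(s(u))$ lie in $\cO_v[[u]]$ and one of them is a unit. They define a morphism
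\[
\Spec\cO_v[[u]][1/\tau]\to C_b.
\]
The homomorphism $\cO_{X,v}\to\cO_v[[u]]$ is regular, so $\cO_v[[u]]$ is a filtered colimit of smooth $\cO_{X,v}$-algebras by Popescu's theorem \cite{pop}. The N\'eron property therefore extends our morphism to $\Spec\cO_v[[u]]\to\cN$. Its restriction to $u=0$ is the section $P_z$.

Let $\zeta_v$ be a local equation for this section at its point above $v$. The pullback of $\zeta_v$ lies in $\cO_v[[u]]$, and its first nonzero term is $\tau^{\kappa a_v}d\zeta_v(\theta)u^\kappa$. Since $d\zeta_v$ generates the conormal bundle at $v$, the section $\theta$ has a pole of order at most $\kappa a_v$. Summing over $v$ gives $\nu(P_z)\leq\kappa(c+e)$, and so $\kappa>J$ by \eqref{hyp}.
\end{proof}

Renumber the coordinates so that $x_0(z)\neq0$, and put $f_i=x_i/x_0$. These are regular functions on $S_F$ near $z$.

\begin{lemma}\label{descend}
There are $\bar f_1,\dots,\bar f_n\in F[[y]]$ with $(1:\bar f_1(0):\dots:\bar f_n(0))=P_z$ such that $G(b+y;1,\bar f_1,\dots,\bar f_n)=0$ for each equation $G$, and such that for all $v$
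\[
f_i(s_v(y))\equiv\bar f_i(y)\pmod{(y)^J}.
\]
\end{lemma}

\begin{proof}
Complete $y=\phi-b$ to a system of \'etale coordinates $(y,w)$, centred at $z$, on an open neighbourhood $\Omega\subset S_F$ on which the $f_i$ are regular. Lemma \ref{schwarz} applies at every point of $S(k)$. It shows that the Hasse derivatives $\partial_w^{(\alpha)}f_i$ with $0<|\alpha|<J$ vanish on $S(k)\cap\Omega$. This set is Zariski dense in $\Omega$, so they vanish identically. Thus $f_i(y,w)\equiv f_i(y,0)$ modulo $(w)^J$ in $F[[y,w]]$, and we take $\bar f_i(y)=f_i(y,0)$. The congruence follows because $s_v(y)$ has coordinates $(y,w_v(y))$ with $w_v(0)=0$.
\end{proof}

\subsection{Rational approximation}

\begin{lemma}\label{pade}
For each $i$ there are $R_i,R_i'\in F[y]$ of degree less than $m$, with $R_i\neq0$, such that $R_i\bar f_i\equiv R_i'\pmod{(y)^J}$.
\end{lemma}

\begin{proof}
Let $a$ be the number of monomials in $y$ of degree less than $m$. The sum of their degrees is $d_0=a(m-1)N/(N+1)$. Consider the $F$-linear map
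\[
\Lambda:(R,R')\mapsto R\bar f_i-R'\bmod(y)^J
\]
on pairs of polynomials of degree less than $m$. Since $J\geq m$, a nonzero element of its kernel has $R\neq0$. Suppose then that $\Lambda$ is injective.

Order the monomials by degree and then lexicographically. The source has a basis whose images have distinct smallest monomials. Let $I$ be the set of these $2a$ monomials, and let $\Delta\in F^\times$ be the minor of $\Lambda$, in the monomial bases, which corresponds to $I$. Multiplication by an invertible power series preserves smallest monomials, and multiplies their coefficients by its constant term. By Lemma \ref{descend}, the corresponding minor of the map
\begin{equation}\label{localmap}
(R,R')\mapsto R\,x_i(s_v(y))-R'x_0(s_v(y))\bmod(y)^J
\end{equation}
is therefore $x_0(z)^{2a}\Delta$, whatever the point $v$.

By Lemmas \ref{bundle} and \ref{lift}(2), there are $t_{v,l}\in F_v^\times$, equal to $1$ for almost all $v$, such that $s_v(t_{v,1}y_1,\dots,t_{v,N}y_N)$ has coefficients in $\cO_v$ and
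\[
\sum_v\ord_vt_{v,l}\leq2c-\deg E_l\leq-B/2\qquad(1\leq l\leq N).
\]
Replacing some of the $t_{v,l}$ by multiples, we may assume that each of these sums equals $-\lceil B/2\rceil$. In multi-index notation, the coefficient of $y^\alpha$ in $x_0(s_v(y))$ or $x_i(s_v(y))$ has order at least $-\ord_vA-\ord_v(t_v^\alpha)$. Expanding the minor of \eqref{localmap}, we obtain
\[
\ord_v\left(x_0(z)^{2a}\Delta\right)\geq-2a\ord_vA-\ord_v(t_v^{\vartheta}),\qquad
\vartheta=\sum_{y^\alpha\in I}\alpha-2\sum_{|\alpha|<m}\alpha\in\Z^N.
\]
Any $2a$ distinct monomials have degrees adding up to at least $d_0+am$. So the sum $|\vartheta|$ of the entries of $\vartheta$ is at least $am-d_0\geq am/(N+1)$. Summing over $v$ now gives
\[
0\geq-2aH+|\vartheta|\lceil B/2\rceil\geq-2aH+\frac{amB}{2(N+1)}.
\]
Hence $m\leq4(N+1)H/B$, contrary to the definition of $m$.
\end{proof}

\subsection*{Proof of Proposition \ref{rigid}}
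For each equation $G$ of $C$, the expression
\[
(R_1\cdots R_n)^D\,G\left(b+y;1,R_1'/R_1,\dots,R_n'/R_n\right)
\]
is a polynomial in $y$ of degree at most $D'+nDm<J$. Modulo $(y)^J$ we may replace each $R_i'$ in it by $R_i\bar f_i$, and then it vanishes by Lemma \ref{descend}. So it is zero, and
\[
\sigma=\left(1:\frac{R_1'}{R_1}(y-b):\dots:\frac{R_n'}{R_n}(y-b)\right)
\]
is a point of $C(F(y))$. For the valuation given by the order of vanishing at the origin, $R_i'/R_i-\bar f_i$ has order at least $J-m+1>0$. Thus $\sigma$ specializes to $P_z$ under the order of vanishing at $b$, and if $\sigma$ is defined at $b$ then $\sigma(b)=P_z$. \qed

\section{Number of curves with a new point}\label{count}

We return to the family $C$ of Theorem \ref{thm1}. Choose polynomial coordinates for each of the finitely many $\sigma\in C(F(y))$, and shrink $U$ so that they have no common zero on it. For a divisor $A$ on $X$, let
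\[
W_A\subset V\times H^0(X,\cO_X(A))^{n+1}
\]
be the set of pairs $(b,x)$ such that $b\in U(F)$, the $x_i$ have no common zero, and $x$ defines a point of $C_b(F)$ different from all these $\sigma(b)$. Expanding the equations $G(b;x)=0$ in a $k$-basis of $F$, we see that $W_A$ is an open subset of the zero set of a collection of polynomials of degree at most $2D$.

\begin{proposition}\label{codim}
There is $\delta_0>0$, depending only on $D$, such that if $0\leq\deg A\leq c_1B$ then the image of $W_A$ in $V$ has codimension greater than $\delta_0B$.
\end{proposition}

\begin{proof}
Suppose that some component of $W_A$ dominates an irreducible $Z\subset V$ of codimension $c\leq\delta_0B$, where $\delta_0\leq1/4$ will be chosen below. Take an irreducible subvariety $W$ of this component which is dominant and generically finite over $Z$. The map $W\to Z$ may be inseparable, and we deal with this by applying a power of Frobenius.

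Let $S$ be a smooth variety, \'etale over the smooth locus of $Z$, whose function field is the separable closure of $k(Z)$ in $k(W)$. Let $\beta:S\to V$ be the natural map. Choose a power $Q$ of $p$ with $k(W)^Q\subset k(S)$. Writing the $x_i$ in a basis of $H^0(X,\cO_X(A))$, we see that their $Q$th powers define, after shrinking $S$, a morphism
\[
S\to H^0(X,\cO_X(QA))^{n+1}.
\]
Shrinking again, we may assume that each $z\in S(k)$ comes from a pair $(b,x)\in W$. It then gives the point $P_z=(x_0^Q:\dots:x_n^Q)$ of $C_b^{(Q)}(F)$. By Lemma \ref{large}(2) and Proposition \ref{lower}, we may also assume that $\nu(P_z)>QB/(4c_2)$ for all $z$.

We apply Proposition \ref{rigid} to $C^{(Q)}$, with $D'=QD$ and $H\leq Qc_1B$. Then $J\leq c_3Q$ for a constant $c_3$, so \eqref{hyp} holds provided that
\[
\frac{B}{4c_2}\geq c_3\left(2c+(N+2)\gamma+1\right).
\]
This condition does not involve $Q$. It is satisfied for large $B$ if we take $\delta_0=1/(16c_2c_3)$.

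The moduli of $C^{(Q)}$ depend on $y$, so $C^{(Q)}(F(y))$ is finite by Samuel's theorem. By Lemma \ref{large}(1), all its elements are defined at the points of a dense open subset of $Z$. Hence a single $\sigma\in C^{(Q)}(F(y))$ satisfies $\sigma(\beta(z))=P_z$ for a Zariski dense set of $z$. Scale its coordinates $\sigma_i\in F(y)$ so that one of them is $1$. Then $\sigma_i(b)\in F^Q$ for $b$ in a dense subset of $Z$.

Now suppose that $\rho\in F(y)$ takes values in $F^p$ on a dense subset of $Z$. On that subset
\[
0=\partial(\rho(b))=(\partial\rho)(b)+\sum_l\frac{\partial\rho}{\partial y_l}(b)\,\partial b_l.
\]
By Lemma \ref{large}(1), $\partial\rho$ and all the $\partial\rho/\partial y_l$ vanish, so $\rho\in F(y)^p$. Applying this repeatedly gives $\sigma_i=\rho_i^Q$ with $\rho_i\in F(y)$. Then $(\rho_0:\dots:\rho_n)$ is a point of $C(F(y))$, and it specializes to $(x_0:\dots:x_n)$ for some $(b,x)\in W$. This contradicts the definition of $W_A$.
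\end{proof}

To pass from dimension to the number of points, we use the following standard bound.

\begin{lemma}\label{bezout}
Let $W$ be an open subset of the zero set in $\A^l_k$ of a collection of polynomials of degree at most $d$, where $d\geq1$. If the image of $W$ under a coordinate projection has dimension at most $r$, then it contains at most $d^lq^r$ points with coordinates in $\F_q$.
\end{lemma}

\begin{proof}
By B\'ezout's inequality \cite{he}, the degrees of the irreducible components of $W$ add up to at most $d^l$, and taking the closure of the image under a projection does not increase the degree. An irreducible affine variety of degree $d_1$ and dimension $r_1$ has at most $d_1q^{r_1}$ points with coordinates in $\F_q$. This follows by induction, slicing with the $q$ level sets of a nonconstant coordinate.
\end{proof}

We can now count. Use coordinates on $V$ coming from an $\F_q$-basis of $L$, and assume that $c_1\geq2D$. If $0\leq\deg A\leq c_1B$, then $W_A$ lies in an affine space of dimension at most
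\[
N(DB+1)+(n+1)(c_1B+1)\leq c_4B.
\]
The $b\in L$ outside $U$ form a proportion $O(q^{-B})$. The condition $\Theta(b,\partial b)=0$ is given by equations of degree at most $c_1$ on $V$, and it has codimension greater than $B/4$ by Lemma \ref{large}(1). By Lemma \ref{bezout}, it holds for a proportion at most $c_1^{c_4B}q^{-B/4}$ of $L$.

Let $b$ be one of the remaining elements of $L$, and let $P\in C_b(K)$ be new. Then $P\neq\sigma(b)$ for all $\sigma\in C(F(y))$. Indeed, if $P=\sigma(b)$, all the conjugates of $\sigma$ under $\operatorname{Gal}(k/\F_q)$ specialize to $P$. By the choice of $U$ they coincide, so that $\sigma\in C(K(y))$. Moreover $h(P)\leq c_1B$ by Proposition \ref{upper}. So $b$ lies in the image of $W_A$ for a divisor $A$ of $K$ of degree $h(P)$, and this image depends only on the class of $A$. There are $O(B)$ such classes, because $K$ has finite class number. By Proposition \ref{codim} and Lemma \ref{bezout}, the proportion in Theorem \ref{thm1} is at most
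\[
O\left(q^{-B}\right)+c_1^{c_4B}q^{-B/4}+O\left(B\,c_1^{c_4B}q^{-\delta_0B}\right).
\]
Taking $q_0=(2c_1)^{2c_4/\delta_0}$ and $\delta=\delta_0/2$ completes the proof of Theorem \ref{thm1}.

\section{Plane curves and hyperelliptic curves}

\subsection*{Proof of Corollary \ref{plane}}
Let $C$ be the plane curve of degree $d$ whose $N=\binom{d+2}{2}$ coefficients are the $y_i$. Its complexity is bounded in terms of $d$. The classes $\KS(\partial/\partial y_i)$ span the image of the connecting map $H^0(\cO_C(d))\to H^1(T_C)$, whose kernel is a quotient of $H^0(T_{\P^2}|_C)$. The map $H^1(\cO_C)\to H^1(\cO_C(1))^3$ is injective, being dual to the surjection $H^0(\cO_C(d-4))^3\to H^0(\cO_C(d-3))$. So the Euler sequence gives $h^0(T_{\P^2}|_C)=8$. Since $h^0(\cO_C(d))\geq N-1\geq14$, the family varies separably.

The total space of the family in $\A^N\times\P^2$ is a vector bundle over $\P^2$. Its Picard group is generated by $\cO(1)$ and surjects onto $\Pic C$. Thus every divisor on $C$ has degree divisible by $d$, and $C(K(y))$ is empty. Theorem \ref{thm1} now gives the result. \qed

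\subsection*{Proof of Corollary \ref{hyper}}
In both cases we embed the curve in $\P^{g+2}$ by $(w:1:x:\dots:x^{g+1})$. The image is cut out by quadrics whose coefficients have degree at most $1$ in the $a_i$, so the complexity is bounded in terms of $g$. A trivial first order deformation of the curve deforms the branch divisor of the canonical map by an infinitesimal automorphism of $\P^1$, and these form a space of dimension $3$. Varying the $a_i$ gives a space of deformations of the branch divisor of dimension at least $2g+1\geq5$. So both families vary separably.

In case (1), the total space of the family is an affine bundle over the total space of $\cO_{\P^1}(g+1)$, since the equation is affine linear in the $a_i$. Hence $\Pic C$ is generated by a class of degree $2$, and $C(K(y))$ is empty. In case (2), solving for $a_{2g+1}$ shows that the total space of the affine curves is an affine space. Hence $\Pic C$ is generated by the point at infinity. Every point of $C(K(y))$ is then linearly equivalent to this point, and so equal to it. We apply Theorem \ref{thm1} with $E_i=E$ in the first case and $E_i=iE$ in the second. \qed

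\subsection*{Proof of Proposition \ref{local}}
We use a sieve over places, as in \cite{pv,po}, and we may assume that $q$ is large in terms of $d$. Let $Y\subset\A^N$ be the cone of forms which are zero or geometrically reducible. It is closed, of codimension at least $2$ and of bounded degree. By the Weil bound, a form outside $Y$ over an extension of $\F_q$ has a smooth rational zero. By Hensel's lemma, a form $b$ is therefore soluble at every place where its reduction lies outside $Y$. At infinity, the reduction is the coefficient of $t^B$.

At a place of degree $i\leq B$ the reduction is uniformly distributed, so it lies in $Y$ with probability $O_d(q^{-2i})$. There are at most $2q^i$ such places, and all the places of degree at most $B$ contribute $O_d(1/q)$.

For the other places, make a linear change of coordinates over $\F_q$ so that the last coordinate axis is not contained in $Y$. There are nonzero polynomials $R_1,R_2$ over $\F_q$, of bounded degree and vanishing on $Y$, such that $R_1$ does not involve $y_N$ and $R_2$ is monic in $y_N$. Choose $b_1,\dots,b_{N-1}$ first. Outside an event of probability $O_d(q^{-B})$, the polynomial $R_1(b)\in\F_q[t]$ is nonzero, and then it has $O_d(1)$ prime factors of degree greater than $B$. The possible values of $b_N$ are distinct modulo each of these primes, so each prime divides $R_2(b)$ for only $O_d(1)$ of them. The places of degree greater than $B$ thus contribute $O_d(q^{-B})$. \qed

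\end{document}
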